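\documentclass[reqno,11pt,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\cF}{{\mathcal{F}}}
\newcommand{\cP}{{\mathcal{P}}}
\newcommand{\cR}{{\mathcal{R}}}
\newcommand{\cT}{{\mathcal{T}}}
\newcommand{\cU}{{\mathcal{U}}}
\newcommand{\e}{{\epsilon}}
\newcommand{\vp}{{\varphi}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\allowdisplaybreaks \numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[The Weyl multiplier for orthogonal polynomials]{The exact Weyl multiplier for series in orthogonal polynomials on the real line}
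\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Orthogonal polynomials, Jacobi matrix, almost everywhere convergence, Weyl multiplier, Menshov--Rademacher theorem}
\subjclass{42C05, 42C10, 47B36}

\begin{document}

\begin{abstract}
A series in a general orthonormal system converges almost everywhere if $\sum |c_n|^2\log^2 n<\infty$, and the factor $\log^2 n$ cannot be lowered. We consider the orthonormal polynomials of an arbitrary measure on the real line. We prove that for these systems $\log^2 n$ can always be replaced by $(\log n/\log\log n)^2$, and that this order is exact.
\end{abstract}

\maketitle

\section{Introduction}

A sequence $w(n)\ge 0$ is called a Weyl multiplier for an orthonormal system $\{\phi_n\}$ if $\sum |c_n|^2w(n)<\infty$ implies that $\sum c_n\phi_n$ converges almost everywhere. By the theorem of Menshov \cite{Me} and Rademacher \cite{Ra}, $\log^2(n+2)$ is a Weyl multiplier for every orthonormal system. Menshov also showed that no sequence of smaller order has this property. At the other extreme, Carleson's solution \cite{Ca} of Lusin's problem says that $w\equiv1$ works for the trigonometric system. To locate a given class of systems between these two extremes is a basic problem in the theory of orthogonal series.

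We consider the class of orthogonal polynomials. Let $\mu$ be a probability measure on $\bbR$ with infinite support and finite moments. Its orthonormal polynomials satisfy
\[
xp_n(x)=a_{n+1}p_{n+1}(x)+b_np_n(x)+a_np_{n-1}(x),\qquad p_{-1}=0,
\]
so that the partial sums
\[
S_n(x)=\sum_{k<n}c_kp_k(x)
\]
are those of the eigenfunction expansion of a Jacobi matrix $J$.

The classical convergence theorems require regularity of $\mu$. Under boundedness assumptions on the weight and on the polynomials, $\log n$ is a Weyl multiplier, see the book of Alexits \cite{Al}. For generalized Jacobi weights, Carleson's theorem carries over \cite{Ba}. On the unit circle, Denisov \cite[Theorem 1.3]{De} recently disproved the analog of Lusin's conjecture: there is a Szeg\H{o} measure for which a series with $\ell^2$ coefficients diverges everywhere. When no regularity is assumed, the criteria in use are those valid for all orthonormal systems; cf.\ the discussions in \cite{De,BN}. To our knowledge, no sequence $o(\log^2n)$ was known to be a Weyl multiplier for all measures on $\bbR$.

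We show that such a sequence exists, and we find the best one. Denote
\[
\Lambda(n)=\frac{\log (n+16)}{\log\log (n+16)}.
\]

\begin{theorem}\label{mt}
\begin{itemize}
\item[(i)] There is an absolute constant $C$ such that for all $\mu$, $N$ and $c_k\in\bbC$,
\begin{equation}\label{eq:max}
\Big\|\max_{n\le N}|S_n|\Big\|_{L^2(\mu)}\le C\Lambda(N)\Big(\sum_{k<N}|c_k|^2\Big)^{1/2}.
\end{equation}
\item[(ii)] For every $\mu$, the condition $\sum|c_n|^2\Lambda(n)^2<\infty$ implies that $\sum c_np_n$ converges $\mu$-almost everywhere.
\item[(iii)] There is a compactly supported singular continuous measure $\mu$ with the following property. Whenever $0\le w(n)=o(\Lambda(n)^2)$, there is $c\in\ell^2$ with $\sum|c_n|^2w(n)<\infty$ and $\sup_n|S_n(x)|=\infty$ for every $x\in\supp\mu$.
\end{itemize}
\end{theorem}

By (ii) and Kronecker's lemma, the partial sums of every $L^2(\mu)$ function are $o(\log n/\log\log n)$ almost everywhere.

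The main part of the theorem is (i). Its proof rests on a function $\ell_B(z)$ which measures how strongly a block $B$ of the Jacobi matrix attenuates solutions at a complex energy $z$, see Definition \ref{def:op}. It is a form of Potapov's modulus of the transfer matrix \cite{Po}, and the determinant which defines it is familiar from subordinacy theory \cite{JL,KKL}. We show that $\ell_B$ is superadditive in $B$ and obeys Harnack's inequality in $z$. Near an energy where it is small, the polynomials with indices in $B$ span an almost finite-dimensional space, of bounded dimension. Near an energy where it is large, polynomials from opposite sides of $B$ are almost orthogonal.

We expand $n$ in a base $K$ which is a small power of $\log N$. This splits $S_n(x)$ into about $\Lambda(N)$ terms, which we call opaque or transparent. Opaque terms are estimated in long groups by a Wronskian inequality. A transparent term is, up to harmless corrections, locally orthogonal to the terms far below it. For such sums we prove a maximal inequality by enclosing the possible partial sums in polytopes with few vertices. This step is related to tree martingales \cite{FS} and to the use of convex bodies for matrix weights \cite{NPTV}. We also use Fefferman's ordering of tiles \cite{Fe} and the random lattices of Nazarov, Treil and Volberg \cite{NTV}. The measure in (iii) comes from a degenerate form of the renormalization of orthogonal polynomials under a polynomial map \cite{BGH,BBM,GV}.

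Our argument depends on the three-term recurrence. We do not know whether \eqref{eq:max} holds for orthogonal polynomials on the unit circle.

\noindent\textbf{Structure of the paper:} Section 2 contains the properties of $\ell_B$ and the splitting of the partial sums. Opaque terms are treated in Section 3 and transparent terms in Section 4. In Section 5 we construct divergent series and complete the proof of Theorem \ref{mt}.

\section{Blocks of a Jacobi matrix and their opacity}

We write $X\lesssim Y$ if $X\le CY$ with an absolute constant, and $\|\cdot\|$ for the norm of $L^2(\mu)$. A \emph{block} is a set $B=[m,n)$ of consecutive nonnegative integers. We denote by $H_B$ the real span of $\{p_k\}_{k\in B}$, and by $f_B$ the orthogonal projection of $f$ onto $H_B$.

\subsection{Background: Wronskians and transfer matrices}

Put $a_0=1$. A solution is a sequence $(v_k)_{k\ge-1}$ with
\begin{equation}\label{eq:rec}
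a_{k+1}v_{k+1}+b_kv_k+a_kv_{k-1}=zv_k,\qquad k\ge0.
\end{equation}
The Wronskian $W(v,w)=a_k(v_{k-1}w_k-v_kw_{k-1})$ of two solutions does not depend on $k$, and
\[
v_jw_k-v_kw_j=W(v,w)\,g_{jk}(z),
\]
where $k\mapsto g_{jk}$ is the solution with $g_{jj}=0$, $g_{j,j+1}=1/a_{j+1}$. For $j<k$, the polynomial $g_{jk}$ is a multiple of the characteristic polynomial of $J$ restricted to $[j+1,k)$. Thus it has only real zeros.

\begin{definition}\label{def:op}
The \emph{opacity} $\ell_B(z)$ of a block $B$ at $z\in\bbC_+$ is defined by
\[
\sinh\ell_B(z)=\tau_B(z)\Im z,\qquad \tau_B(z)^2=\sum_{j,k\in B,\ j<k}|g_{jk}(z)|^2 .
\]
\end{definition}

We have $\tau_B=0$ if $|B|\le1$, and $\tau_B>0$ on $\bbC$ otherwise. Since the zeros are real, $\tau_B(x+i\eta)$ is nondecreasing in $|\eta|$. In particular, $\ell_B(x+i\eta)$ is nondecreasing in $\eta$. Denoting by $(\cdot,\cdot)_B$ and $|\cdot|_B$ the inner product and norm of $\ell^2(B)$, we get from Lagrange's identity
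\begin{equation}\label{eq:gram}
|v|_B^2|w|_B^2-|(v,w)_B|^2=|W(v,w)|^2\tau_B(z)^2 .
\end{equation}

\begin{lemma}\label{l:harnack}
If $B_1,\dots,B_r$ are disjoint blocks contained in $B$, then $\sum\ell_{B_i}\le\ell_B$. Moreover,
\begin{equation}\label{eq:harnack}
\ell_B(z)\le\frac{|z-\overline{z_0}|^2}{\Im z\,\Im z_0}\,\ell_B(z_0),\qquad z,z_0\in\bbC_+ .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $B=[m,n)$ has at least two elements. Consider the Hermitian forms $F_k(v)=2a_k\Im(v_k\overline{v_{k-1}})$ on the space of solutions. In a basis $v,w$ each of them has determinant $-|W(v,w)|^2$. By \eqref{eq:rec},
\[
F_n(v)-F_m(v)=2|v|_B^2\Im z,
\]
which is positive definite. So there is a basis with $|W|=1$ in which
\[
F_m=|\xi_1|^2-|\xi_2|^2,\qquad F_n=\alpha|\xi_1|^2-\alpha^{-1}|\xi_2|^2,\qquad \alpha>1.
\]
By \eqref{eq:gram}, the determinant $(\alpha-1)(1-\alpha^{-1})$ of $F_n-F_m$ equals $4\sinh^2\ell_B$. Hence
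\begin{equation}\label{eq:min}
e^{2\ell_B(z)}=\alpha=\min\{F_n(v)/F_m(v)\mid F_m(v)>0\}.
\end{equation}
Since $F_k(v)$ is nondecreasing in $k$, this gives the first claim.

Let $U_k=(v_k,a_kv_{k-1})^\top$. Then $U_n=\cT(z)U_m$, where $\cT$ is a matrix polynomial of determinant one. As a function of $U_k$, the form $F_k$ is $SL_2(\bbR)$-invariant, and it is positive exactly when the ratio of the entries of $U_k$ lies in $\bbC_+$. Take a minimizer in \eqref{eq:min} at $z_0$, and choose $A\in SL_2(\bbR)$ so that $AU_n$ is proportional to $U_m$.

For each $z\in\bbC_+$, the M\"obius map of $A\cT(z)$ sends the closed half-plane into the open one, so it has a fixed point in $\bbC_+$. By \eqref{eq:min}, the corresponding eigenvalue $\kappa(z)$ satisfies $\log|\kappa(z)|\ge\ell_B(z)>0$, with equality at $z_0$. The other eigenvalue is $1/\kappa(z)$, so $\kappa$ is analytic. Harnack's inequality for the positive harmonic function $\log|\kappa|$ gives \eqref{eq:harnack}.
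\end{proof}

\subsection{Local estimates in $L^2(\mu)$}

For $z\in\bbC_+$ and real functions $h,\phi$ let
\[
\langle h,\phi\rangle_z=\int\frac{h(y)\phi(y)}{|y-z|^2}\,\mu(dy),\qquad \|h\|_z^2=\langle h,h\rangle_z .
\]
For an interval $I\subset\bbR$ with center $x_I$ let
\[
z_I=x_I+i|I|,\qquad \|h\|_I=|I|\,\|h\|_{z_I}.
\]
Note that $\|1_Ih\|\le2\|h\|_I$. By \eqref{eq:harnack}, for $x\in I$ the values of $\ell_B$ at $x+i|I|$ and at $z_I$ differ by a factor of at most $5$.

We say that two polynomials are \emph{separated by $B$} if one of them belongs to $H_{B'}$ and the other to $H_{B''}$, where $B'$ lies to the left of $B$ and $B''$ to the right.

\begin{lemma}\label{l:sep}
If $h$ and $\phi$ are separated by $B$, $|B|\ge2$, then
\[
|\langle h,\phi\rangle_z|\le\frac{\|h\|_z\|\phi\|_z}{\sinh\ell_B(z)},\qquad
\|h\|_z\le\Big(1+\frac1{\ell_B(z)}\Big)\|h+\phi\|_z .
\]
\end{lemma}

\begin{proof}
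Put $v_k=\int\frac{hp_k}{y-z}\,d\mu$ and $w_k=\int\frac{\phi p_k}{y-z}\,d\mu$. Then $(J-z)v=\hat h$ and $(J-z)w=\hat\phi$, where the hat denotes the sequence of coefficients. Thus $v$ and $w$ satisfy \eqref{eq:rec} for $k\in B=[m,n)$. The numbers $W_k=a_k(v_{k-1}w_k-v_kw_{k-1})$ obey $W_0=0$ and $W_{k+1}-W_k=v_k\hat\phi_k-w_k\hat h_k$. Summing over $k<m$ we get
\[
|W_m|=\Big|\int\frac{h\phi}{y-z}\,d\mu\Big|\ge|\langle h,\phi\rangle_z|\Im z .
\]
By \eqref{eq:gram} and Bessel's inequality, $|W_m|\tau_B\le|v|_B|w|_B\le\|h\|_z\|\phi\|_z$. This is the first estimate. Replacing $w$ by $v+w$ does not change $W_m$, so the same estimate holds with $\|h+\phi\|_z$ in place of $\|\phi\|_z$. It remains to write $\|h\|_z^2=\langle h,h+\phi\rangle_z-\langle h,\phi\rangle_z$.
\end{proof}

\begin{lemma}\label{l:rank}
Let $\ell_B(z_I)\le\e\le1$ and let $D$ be a positive integer. On a subspace of $H_B$ of codimension at most $4(D+1)$,
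\[
\|1_I\phi\|\le2(4\e)^D\|\phi\|_I .
\]
\end{lemma}

\begin{proof}
Let $z=z_I$, $B=[m,n)$, and let $\phi$ be in the complexification of $H_B$. The sequence $\hat\psi_k=\sum_{j<k}g_{jk}(z)\hat\phi_j$ solves $(J-z)\hat\psi=\hat\phi$. Under the two linear conditions $\hat\psi_{n-1}=\hat\psi_n=0$ it is supported in $B$. Then $\phi=(y-z)\psi$, and $\|\psi\|\le\tau_B(z)\|\phi\|$ by the Cauchy--Schwarz inequality.

Repeat this $D+1$ times. Under $2(D+1)$ complex linear conditions we obtain
\[
\phi=(y-z)^{D+1}\chi,\qquad \|\chi\|\le\tau_B(z)^D\|\phi\|_z .
\]
The claim follows, since $|y-z|\le2|I|$ on $I$ and $|I|\tau_B(z)\le\sinh\e\le2\e$.
\end{proof}

The next lemma will allow us to sum the norms $\|h\|_I^2$ over a partition.

\begin{lemma}\label{l:sum}
Let $t\ge1$, $y\in\bbR$, $\rho>0$ and $\ell_B(y+i\rho)\ge1$. For any family of disjoint intervals with $\ell_B(z_I)\le t$ and $|z_I-y|\ge\rho$,
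\[
\sum_I\frac{|I|^2}{|z_I-y|^2}\lesssim t .
\]
\end{lemma}

\begin{proof}
Assume $y=0$ and set $M(r)=\max_{|z|\le r}\log(r\tau_B(z))$. Then $M(r)\ge\log(r/\rho)$ for $r\ge\rho$. For $r=4^j\rho$, $j\ge1$, consider the intervals with $r/8\le|z_I|<r/2$. They lie in $[-r,r]$, and they contribute at most $64r^{-2}\sum|I|^2\lesssim1$. There are $O(t)$ such $r$ with $M(r)<20t$, so from now on we assume $M(r)\ge20t$.

The intervals with $|I|\le re^{-M(r)/4}$ contribute $O((\rho/r)^{1/4})$, which is summable in $j$. Call the others long. For $x\in I$ we have $|I|\tau_B(x)\le\sinh\ell_B(x+i|I|)\le e^{5t}$. Hence $\log(r\tau_B(x))\le M(r)/2$ on long intervals. The function
\[
G(z)=M(4r)-\log(4r\tau_B(z))
\]
is nonnegative and superharmonic in $|z|<4r$. It is at least $M(4r)/3$ on long intervals, and $G(z_0)\le M(4r)-M(r)$ at some point with $|z_0|\le r$.

We have $\int_{-r}^rG(x)\,dx\lesssim rG(z_0)$. Indeed, by the Riesz representation it suffices to check this for positive harmonic functions and for Green functions of the disk. For harmonic functions, and for poles outside $|z|<2r$, it is Harnack's inequality. For the other poles, the integral is $O(r)$ and the value at $z_0$ is bounded below.

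Therefore the long intervals have total length $\lesssim r(M(4r)-M(r))/M(4r)$. Also, by monotonicity and \eqref{eq:harnack}, each of them satisfies
\[
M(4r)\le\max_{|x|\le4r}\ell_B(x+4ir)\lesssim\frac{tr}{|I|}.
\]
Thus they contribute at most a constant times
\[
t\,\frac{M(4r)-M(r)}{M(4r)^2}\le\frac t{M(r)}-\frac t{M(4r)},
\]
and the sum over $j$ telescopes.
\end{proof}

\subsection{Opaque and transparent levels}

Until the end of Section 4, $K$ is a power of $2$ larger than an absolute constant,
\begin{equation}\label{eq:par}
t=K^3,\qquad s=K^9,\qquad L=K^{16},\qquad N=K^L,
\end{equation}
and $f=\sum_{k<N}c_kp_k$ is real with $\|f\|=1$. Maxima in $n$ are taken over $0\le n<N$. Our goal is $\|\max_n|S_n|\|\lesssim L$.

A \emph{cell} of level $k$ is a block $[jK^k,(j+1)K^k)\subset[0,N)$. Let $\omega_k(n)$ be the cell of level $k$ which contains $n$. A cell $\omega$ of level $k<L$ lies in a cell $\hat\omega$ of level $k+1$. We write
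\[
f_{\hat\omega}=f_\omega^-+f_\omega+f_\omega^+,
\]
where $f_\omega^-$ and $f_\omega^+$ collect the indices to the left and to the right of $\omega$. Then
\begin{equation}\label{eq:digits}
S_n=\sum_{k=0}^{L-1}f^-_{\omega_k(n)},\qquad
\sum_{\omega\text{ of level }k}\big(\|f_\omega^-\|^2+\|f_\omega^+\|^2\big)\le K .
\end{equation}

Let $\omega$ have level $k$ with $js<k<(j+1)s$. Its \emph{bricks} are the cells $\beta\subset\omega$ of level $js$. Denote by $\beta^-$ and $\beta^+$ the parts of $\omega$ to the left and to the right of $\beta$, and put
\[
\lambda_\omega(z)=\min_\beta\max\{\ell_{\beta^-}(z),\ell_{\beta^+}(z)\}\le\ell_\omega(z).
\]
This continuous function satisfies \eqref{eq:harnack} and is nondecreasing in $\Im z$. It tends to $0$ locally uniformly as $\Im z\to0$, and to $\infty$ as $\Im z\to\infty$. Thus
\[
r_\omega(y)=\dist\big(y,\{z\in\bbC_+\mid\lambda_\omega(z)\ge t\}\big)
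\]
is positive, finite and $1$-Lipschitz on $\bbR$.

Fix a dyadic lattice on $\bbR$; it will be specified in Section 4. Let $\cF_\omega$ be the partition of $\bbR$ into maximal dyadic intervals with $|I|\le\inf_Ir_\omega$. By maximality,
\begin{equation}\label{eq:whitney}
|I|\le r_\omega(y)<4|I|,\qquad y\in I\in\cF_\omega .
\end{equation}

\begin{lemma}\label{l:part}
\begin{itemize}
\item[(a)] For $I\in\cF_\omega$ we have $t/11\le\lambda_\omega(z_I)\le t$.
\item[(b)] Let $I\in\cF_\omega$. A family of disjoint blocks $B$, each a union of bricks of $\omega$ with $\ell_B(z_I)>1/(5K)$, has at most $11K^4$ members.
\item[(c)] For $h\in L^2(\mu)$ we have $\sum_{I\in\cF_\omega}\|h\|_I^2\lesssim t\|h\|^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The upper bound follows from $|z_I-x_I|\le r_\omega(x_I)$. By \eqref{eq:whitney} and monotonicity, $\lambda_\omega(x+4i|I|)\ge t$ for some $x$ with $|x-x_I|<4|I|$. Now \eqref{eq:harnack} gives the lower bound.

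(b) By (a), some brick $\beta$ has $\ell_{\beta^\pm}(z_I)\le t$ for both signs. At most one of the blocks contains $\beta$. By superadditivity, each of $\beta^\pm$ contains at most $5Kt$ of them.

(c) We have to show that $\sum_I|I|^2/|z_I-y|^2\lesssim t$ for each $y$. Let $\rho$ be the length of the interval of $\cF_\omega$ containing $y$. By \eqref{eq:whitney}, every $I\in\cF_\omega$ satisfies $\rho\le 4|I|+|y-x_I|\le5|z_I-y|$. So the intervals with $|z_I-y|<\rho$ contribute $O(1)$.

By (a), $\lambda_\omega(y+i\rho)\ge1$. Hence for each brick $\beta$, one of $\beta^\pm$ has opacity at least $1$ at $y+i\rho$. Let $B^-$ be the shortest block of the form $\beta^-$ with this property, and define $B^+$ in the same way; one of them may be absent. The brick used in (b) shows that each $I$ satisfies $\ell_{B^-}(z_I)\le t$ or $\ell_{B^+}(z_I)\le t$. Apply Lemma \ref{l:sum} to $B^-$ and $B^+$.
\end{proof}

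\begin{definition}
A brick $\beta$ of $\omega$ is \emph{transparent over} $I\in\cF_\omega$ if
\[
\sup_{x\in I}\ell_\beta(x+i|I|)\le1/K,
\]
and \emph{opaque over} $I$ otherwise. A level $k$, not divisible by $s$, is \emph{transparent at} $(y,n)$ if the brick of $\omega_k(n)$ containing $n$ is transparent over the interval of $\cF_{\omega_k(n)}$ containing $y$. All other levels are \emph{opaque at} $(y,n)$.
\end{definition}

Accordingly, we split the first sum in \eqref{eq:digits} as
\[
S_n(y)=S_n^{\rm op}(y)+S_n^{\rm tr}(y).
\]

\section{Main theorem: opaque case}

\begin{lemma}\label{l:initial}
For each $(y,n)$ and $j$, the opaque levels in $[js,(j+1)s)$ form an initial segment.
\end{lemma}

\begin{proof}
Let the levels of $\omega$ and $\hat\omega$ lie strictly between $js$ and $(j+1)s$. If a brick of $\hat\omega$ lies in $\omega$, then its two sides in $\hat\omega$ contain its two sides in $\omega$. Otherwise one of its sides contains $\omega$. Hence $\lambda_{\hat\omega}\ge\lambda_\omega$, and $\cF_{\hat\omega}$ refines $\cF_\omega$. By monotonicity in $\Im z$, a brick which is transparent over an interval is transparent over its subintervals.
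\end{proof}

\begin{theorem}\label{thm:op}
For every dyadic lattice, $\|\max_n|S_n^{\rm op}|\|\lesssim L$.
\end{theorem}

\begin{proof}
Fix $j$. Let $k$ be the last level in $[js,(j+1)s)$ which is opaque at $(y,n)$, and put $\omega=\omega_k(n)$, $\beta=\omega_{js}(n)$. By Lemma \ref{l:initial}, the opaque levels in this range contribute $f_{\beta^-}(y)+f_\omega^-(y)$, where the first term is absent if $k=js$. This is at most $\sqrt2\,G_j(y)$ in modulus, where
\[
G_j^2=\sum_\omega\Big(|f_\omega^-|^2+\sum_{I\in\cF_\omega}\ \sum_{\beta\text{ opaque over }I}1_I|f_{\beta^-}|^2\Big).
\]
Here $\omega$ runs over the cells with level in $[js,(j+1)s)$, and the inner sum is omitted at level $js$.

If $\beta$ is opaque over $I$, then $\ell_\beta(z_I)>1/(5K)$. The polynomials $f_{\beta^-}$ and $f_{\beta^+}$ are separated by $\beta$, and their sum is $f_\omega-f_\beta$. By Lemma \ref{l:sep},
\[
\|1_If_{\beta^-}\|^2\lesssim K^2\big(\|f_\omega\|_I^2+\|f_\beta\|_I^2\big).
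\]
Using Lemma \ref{l:part}(b) and (c), we obtain
\[
\sum_{I\in\cF_\omega}\ \sum_{\beta\text{ opaque over }I}\|1_If_{\beta^-}\|^2
\lesssim K^2t\Big(K^4\|f_\omega\|^2+\sum_\beta\|f_\beta\|^2\Big)\lesssim K^9\|f_\omega\|^2 .
\]
Together with \eqref{eq:digits} this gives $\|G_j\|^2\lesssim sK^9=s^2$. There are $L/s$ values of $j$, and the claim follows.
\end{proof}

\section{Main theorem: transparent case}

\subsection{Convex Hull Lemma}

In this subsection, orthogonal polynomials play no role.

\begin{lemma}\label{l:hull}
Let $A$ be a finite subset of a Euclidean space of dimension at most $d$. There is a subset $A'$ of the same space with $|A'|\lesssim d^2\log(2dL)$ such that
\[
A\subset\conv A',\qquad \sum_{v\in A'}\|v\|^2\le\Big(1+\frac1L\Big)\sum_{v\in A}\|v\|^2 .
\]
\end{lemma}

\begin{proof}
Let $m=\lceil2d^2\log(2d^2L)\rceil$; we may assume $|A|>m$. List the points as $v_1,v_2,\dots$ with nonincreasing norms $r_j$, and put $\Sigma_j=\sum_{i\ge j}r_i^2$. The points $v_j,v_{j+1},\dots$ lie in the convex hull of the vectors $\pm\sqrt d\,r_je_i$, where $\{e_i\}$ is an orthonormal basis. The squared norms of these vectors add up to at most $2d^2r_j^2$.

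If $2d^2r_j^2\le\Sigma_j$ for some $j\le m$, replace $v_j,v_{j+1},\dots$ by these vectors. Otherwise $\Sigma_{j+1}\le(1-\frac1{2d^2})\Sigma_j$ for all $j\le m$. Then $2d^2r_{m+1}^2\le\Sigma_1/L$, and we make the replacement with $j=m+1$.
\end{proof}

A \emph{rectangle} is a set $R=I_R\times\Gamma_R$, where $I_R\subset\bbR$ is an interval and $\Gamma_R$ is a nonempty set of integers in $[0,N)$. Let $\cR_1,\dots,\cR_L$ be at most countable families, each consisting of disjoint rectangles. We call them \emph{nested} if for $R\in\cR_j$, $R'\in\cR_k$, $j<k$,
\begin{equation}\label{eq:nested}
R\cap R'\ne\emptyset\quad\Longrightarrow\quad I_{R'}\subset I_R,\quad\Gamma_{R'}\supset\Gamma_R .
\end{equation}
We regard the real space $L^2(I,\mu)$ as a subspace of $L^2(\mu)$.

\begin{lemma}\label{l:tree}
Let the families $\cR_j$ be nested. For each rectangle $R$, let $u_R\in L^2(I_R,\mu)$, and let $E_R$ be the orthogonal projection onto a subspace of $L^2(I_R,\mu)$ of dimension at most $d$. For $R\in\cR_j$ put
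\[
\e_R=\|E_Ru_R\|+\sum_{k>j}\Big(\sum_{R'\in\cR_k,\ R'\cap R\ne\emptyset}\|(1-E_{R'})1_{I_{R'}}u_R\|^2\Big)^{1/2}.
\]
Then
\[
\Big\|\max_n\Big|\sum_{R:\,n\in\Gamma_R}u_R\Big|\Big\|^2\lesssim d^2\log(2dL)\sum_R\|u_R\|^2+L\sum_R\e_R^2 .
\]
\end{lemma}

\begin{proof}
We may assume that the right hand side is finite. Put $u_R^\perp=u_R-E_Ru_R$. Let $E_n^k$ be the orthogonal projection which acts as $E_R$ on $L^2(I_R,\mu)$ for each $R\in\cR_k$ with $n\in\Gamma_R$, and as the identity outside these intervals. Define
\[
Y_n^0=0,\qquad Y_n^k=E_n^kY_n^{k-1}+\sum_{R\in\cR_k,\ n\in\Gamma_R}u_R^\perp .
\]
Then $Y_n^L=\sum_{R:\,n\in\Gamma_R}\tilde u_R$, where $\tilde u_R=E_n^L\cdots E_n^{j+1}u_R^\perp$ for $R\in\cR_j$. By \eqref{eq:nested}, $\tilde u_R$ is supported in $I_R$ and does not depend on $n\in\Gamma_R$. Since projections are contractions,
\[
\|\tilde u_R-u_R\|\le\|E_Ru_R\|+\sum_{k>j}\|E_n^ku_R-u_R\|=\e_R .
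\]
A point $(y,n)$ lies in at most $L$ rectangles. Hence
\[
\max_n\Big|Y_n^L-\sum_{R:\,n\in\Gamma_R}u_R\Big|^2\le L\sum_R|\tilde u_R-u_R|^2,
\]
and it remains to estimate $\max_n|Y_n^L|$.

Say that $R\in\cR_j$ is \emph{visible} at $(y,k)$ if $j\le k$, $y\in I_R$, and no rectangle of $\cR_{j+1},\dots,\cR_k$ meets $\{y\}\times\Gamma_R$. Let $R\in\cR_k$. By \eqref{eq:nested}, the finitely many rectangles which meet $R$ and are visible at $(y,k-1)$ are the same for all $y\in I_R$. We call them the predecessors of $R$.

By induction on $k$, we construct finite sets $A_R\subset L^2(I_R,\mu)$ such that
\begin{equation}\label{eq:env}
1_{I_R}Y_n^k\in\conv A_R,\qquad R\in\cR_k,\quad n\in\Gamma_R .
\end{equation}
Let $n\in\Gamma_R$. If no earlier rectangle meets $I_R\times\{n\}$, then $Y_n^{k-1}=0$ on $I_R$. Otherwise the last such rectangle $R'\in\cR_j$ is a predecessor of $R$, and $Y_n^{k-1}=Y_n^j$ on $I_R$. Thus $E_RY_n^{k-1}$ lies in the convex hull of
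\[
A=\{0\}\cup\{E_Rv\mid v\in A_{R'},\ R'\text{ a predecessor of }R\}.
\]
Apply Lemma \ref{l:hull} in the range of $E_R$, and set $A_R=A'+u_R^\perp$. Then \eqref{eq:env} holds. Since $u_R^\perp$ is orthogonal to $A'$,
\begin{equation}\label{eq:energy}
\sum_{v\in A_R}\|v\|^2\le\Big(1+\frac1L\Big)\sum_{R'}\sum_{v\in A_{R'}}\|1_{I_R}v\|^2+\alpha\|u_R\|^2,
\end{equation}
where $R'$ runs over the predecessors of $R$ and $\alpha\lesssim d^2\log(2dL)$.

Now define
\[
\Phi_k(y)=\sum_{R\text{ visible at }(y,k)}\ \sum_{v\in A_R}v(y)^2 .
\]
In passing from $\Phi_{k-1}(y)$ to $\Phi_k(y)$, each $R\in\cR_k$ with $y\in I_R$ replaces its predecessors. Two such rectangles have disjoint sets $\Gamma_R$, so they have no common predecessor. By \eqref{eq:energy},
\[
\int\Phi_k\,d\mu\le\Big(1+\frac1L\Big)\int\Phi_{k-1}\,d\mu+\alpha\sum_{R\in\cR_k}\|u_R\|^2 .
\]
Therefore $\int\Phi_L\,d\mu\le e\alpha\sum_R\|u_R\|^2$. Finally, the last rectangle containing $(y,n)$, if there is one, is visible at $(y,L)$. So \eqref{eq:env} gives $\max_n|Y_n^L|^2\le\Phi_L$ almost everywhere.
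\end{proof}

\subsection{Cutoffs and local projections}

For a dyadic interval $I$ we define a cutoff $\vp_I\in C^{100}(\bbR)$, $0\le\vp_I\le1$. It vanishes outside $I$, and it equals $1$ on $I$ except on the two end subintervals of length $|I|/K$. On those it is a rescaled copy of the polynomial $\int_0^xu^{100}(1-u)^{100}du$, $0\le x\le1$. Thus $\vp_I$ is a polynomial of degree at most $201$ on every dyadic interval of length at most $|I|/K$. Denote $\xi_I(y)=(y-x_I)/|I|$.

\begin{lemma}\label{l:screen}
If $h$ and $\phi$ are separated by a block $B$ with $\ell_B(z_I)\ge t/11$, then
\[
\Big|\int\vp_I\xi_I^mh\phi\,d\mu\Big|\lesssim K^{-97}\|h\|_I\|\phi\|_I,\qquad 0\le m\le201 .
\]
\end{lemma}

\begin{proof}
The statement is invariant under translations and dilations, so let $z_I=i$. Put $g=\vp_I\xi_I^m$ and $\eta=K^{-2}$, and let $\cP_\eta$ be convolution with the Poisson kernel at height $\eta$. Then
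\[
g=(1-\cP_\eta)^{100}g-\sum_{j=1}^{100}(-1)^j\binom{100}j\cP_{j\eta}g .
\]
By \eqref{eq:harnack}, $\ell_B(x+ij\eta)\ge cK$ for $x\in I$, with an absolute constant $c>0$. Also $\cP_{j\eta}1_I(y)\lesssim(1+y^2)^{-1}$. So Lemma \ref{l:sep} and the Cauchy--Schwarz inequality give
\[
\Big|\int(\cP_{j\eta}g)h\phi\,d\mu\Big|\le\frac{j\eta}\pi\int_I|\langle h,\phi\rangle_{x+ij\eta}|\,dx\lesssim e^{-cK}\|h\|_I\|\phi\|_I .
\]

The Fourier transform of the remaining term is the product of $(1-e^{-\eta|\theta|})^{100}$ and the Fourier transform of $g$. The first factor and its first two derivatives are $O((\eta|\theta|)^{98})$. The second factor and its first two derivatives are $O((1+|\theta|/K)^{-100})$. By Fourier inversion,
\[
(1+y^2)\,|(1-\cP_\eta)^{100}g(y)|\lesssim\int\frac{(\eta|\theta|)^{98}\,d\theta}{(1+|\theta|/K)^{100}}\lesssim K^{-97}.
\]
Another application of the Cauchy--Schwarz inequality completes the proof.
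\end{proof}

\begin{lemma}\label{l:proj}
Let $\ell_B(z_I)\le1/K$ and $\delta=K^{-40}$. There is an orthogonal projection $E$ onto a subspace of $L^2(I,\mu)$, whose dimension is bounded by an absolute constant $d$, with the following properties.
\begin{itemize}
\item[(a)] If $\phi\in H_B$ and $q$ is a real polynomial of degree at most $201$ with $|q|\le1$ on $I$, then $\|(1-E)1_Iq\phi\|\lesssim\delta\|\phi\|_I$.
\item[(b)] If $h$ is separated from all elements of $H_B$ by a block $B'$ with $\ell_{B'}(z_I)\ge t/11$, then $\|E(\vp_Ih)\|\lesssim\delta\|h\|_I$.
\end{itemize}
\end{lemma}

\begin{proof}
Equip $(H_B)^{202}$ with the norm $(\sum_m\|\phi_m\|_I^2)^{1/2}$, and consider the operator
\[
\Theta(\phi_0,\dots,\phi_{201})=1_I\sum_m\xi_I^m\phi_m
\]
with values in $L^2(I,\mu)$. By Lemma \ref{l:rank} with $D=41$, its restriction to a subspace of bounded codimension $d$ has norm $O(K^{-41})$. Hence at most $d$ singular values of $\Theta$ exceed $\delta$. Let $E$ project onto the span of the corresponding left singular vectors.

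We have $\|(1-E)\Theta\|\le\delta$. This gives (a), because the coefficients of $q$ in powers of $\xi_I$ are bounded. A unit vector $v$ in the range of $E$ is the image under $\Theta$ of a vector of norm at most $\delta^{-1}$. By Lemma \ref{l:screen}, $|\int v\vp_Ih\,d\mu|\lesssim K^{-57}\|h\|_I$, which gives (b).
\end{proof}

\subsection{Summation of the transparent terms}

\begin{theorem}\label{thm:tr}
There is a dyadic lattice for which $\|\max_n|S_n^{\rm tr}|\|\lesssim L$.
\end{theorem}

\begin{proof}
\emph{Choice of the lattice.} Put $\psi_\omega=1-\sum_{I\in\cF_\omega}\vp_I$. Take a random dyadic lattice, in which the grid of each length $2^j$ is uniformly shifted. The function $r_\omega$ does not depend on the lattice. By \eqref{eq:whitney}, the interval of $\cF_\omega$ containing a given $y$ has one of two possible lengths. Hence $\psi_\omega(y)\ne0$ with probability at most $4/K$. In view of \eqref{eq:digits}, we can fix a lattice for which
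\begin{equation}\label{eq:lattice}
\sum_\omega\|\psi_\omega f_\omega^-\|^2\le4L,
\end{equation}
where the sum is over all cells whose level is not divisible by $s$.

\emph{Rectangles.} Fix such a cell $\omega$ and $I\in\cF_\omega$. By Lemma \ref{l:part}(a), to each brick $\beta$ which is transparent over $I$ we can assign a sign $\sigma$ with $\ell_{\beta^\sigma}(z_I)\ge t/11$. For each sign, list these bricks from left to right and cut the list into consecutive groups. Each group in turn is taken as long as possible, subject to $\ell_B(z_I)\le1/K$ for the smallest block $B$ containing it. The smallest block containing two successive groups has opacity greater than $1/K$. So there are $O(K^4)$ groups by Lemma \ref{l:part}(b).

To a group with union $\Gamma$ we associate the rectangle $R=I\times\Gamma$, the smallest block $B_R\supset\Gamma$, the projection $E_R$ given by Lemma \ref{l:proj} for $B_R$ and $I$, and the function
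\[
u_R=\begin{cases}\vp_If_\omega^-,&\sigma=-,\\-\vp_If_\omega^+,&\sigma=+.\end{cases}
\]
The rectangles of one level are disjoint. They cover exactly the points $(y,n)$ at which this level is transparent. Since $f_\omega^-+f_\omega^+=f_{\hat\omega}-f_\omega$, for both signs we have
\[
|f_\omega^--u_R|\le\psi_\omega|f_\omega^-|+|f_{\hat\omega}|+|f_\omega|\qquad\text{on }I.
\]
The sum of $\|f_\omega\|^2$ over all cells equals $L+1$. Applying the Cauchy--Schwarz inequality to the sum over levels and using \eqref{eq:lattice}, we get
\begin{equation}\label{eq:replace}
\Big\|\max_n\Big|S_n^{\rm tr}-\sum_{R:\,n\in\Gamma_R}u_R\Big|\Big\|\lesssim L .
\end{equation}

\emph{Nesting.} Fix $0<a<s$, and let $\cR_j$ consist of the rectangles of level $(j-1)s+a$; for $j>L/s$ it is empty. Suppose that $R\in\cR_j$ and $R'\in\cR_k$, $j<k$, have a common point $(y,n)$. Let $\omega,I,\sigma$ correspond to $R$, and $\omega',I'$ to $R'$. The brick $\beta'$ of $\omega'$ which contains $n$ has level at least $js$. Therefore
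\[
\Gamma_R\subset\hat\omega\subset\beta'\subset\Gamma_{R'}\subset B_{R'} .
\]
Further,
\[
\ell_{\beta'}(y+i|I|)\ge\lambda_\omega(y+i|I|)\ge t/55,\qquad \ell_{\beta'}(y+i|I'|)\le1/K .
\]
Monotonicity gives $|I'|<|I|$, and then \eqref{eq:harnack} gives $|I'|\le220|I|/(tK)\le|I|/K$. Thus \eqref{eq:nested} holds.

\emph{Errors.} In the situation just described, $\vp_I$ is a polynomial on $I'$ and $f_\omega^\sigma\in H_{B_{R'}}$. By Lemma \ref{l:proj}(a),
\[
\|(1-E_{R'})1_{I'}u_R\|\lesssim\delta\|f_\omega^\sigma\|_{I'} .
\]
Next, $f_\omega^\sigma$ is separated from $H_{B_R}$ by $\beta^\sigma$, where $\beta$ is the first brick of the group if $\sigma=-$ and the last one if $\sigma=+$. By Lemma \ref{l:proj}(b),
\[
\|E_Ru_R\|\lesssim\delta\|f_\omega^\sigma\|_I .
\]
The rectangles of one later family which meet $R$ belong to the same cell $\omega'$ and have distinct intervals $I'\subset I$. Consequently,
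\[
\e_R^2\lesssim L\delta^2\sum_{\omega'\supseteq\omega}\ \sum_{I'\in\cF_{\omega'},\ I'\subseteq I}\|f_\omega^\sigma\|_{I'}^2,
\]
where the level of $\omega'$ is congruent to $a$ modulo $s$. There are $O(K^4)$ rectangles for each pair $\omega,I$. So \eqref{eq:digits} and Lemma \ref{l:part}(c) give, for the sums over all families $\cR_j$,
\[
\sum_R\|u_R\|^2\lesssim\frac{K^5L}s,\qquad L\sum_R\e_R^2\lesssim L^3\delta^2t\,\frac{K^5L}s\le\frac{K^5L}s .
\]

We apply Lemma \ref{l:tree} for each $a$ and add the results:
\[
\Big\|\max_n\Big|\sum_{R:\,n\in\Gamma_R}u_R\Big|\Big\|\lesssim s\Big(\frac{K^5L\log L}s\Big)^{1/2}=K^{15}\sqrt{\log L}\lesssim L .
\]
Together with \eqref{eq:replace}, this proves the theorem.
\end{proof}

\section{Main theorem: divergent series}

\subsection{Tensor products}

Here we also use measures with $d<\infty$ atoms, which have orthonormal polynomials $p_0,\dots,p_{d-1}$.

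\begin{lemma}\label{l:tensor}
Let $\nu$ and $\nu'$ be probability measures with finite supports $X$ and $X'$, $|X|=d$. Let $\gamma>0$ be a function on $X$ and $T(y)=\prod_{x\in X}(y-x)$. Denote by $\nu_\e$ the image of $\nu\otimes\nu'$ under the map
\[
y_\e(x,\xi)=x+\e\gamma(x)\xi/T'(x).
\]
Then for $0\le k<d$ and $0\le j<|X'|$,
\[
\lim_{\e\downarrow0}p_{jd+k}(y_\e(x,\xi),\nu_\e)=p_j(\xi,\nu')\,\gamma(x)^jp_k(x,\gamma^{2j}\nu).
\]
\end{lemma}

\begin{proof}
The polynomial $(T(y)/\e)^jy^k$ has degree $jd+k$, and its value at $y_\e(x,\xi)$ tends to $(\gamma(x)\xi)^jx^k$. These limits form a basis of $L^2(\nu\otimes\nu')$. Orthonormalizing them in the order of $jd+k$ gives the right hand side. The Gram--Schmidt process is continuous, so the claim follows.
\end{proof}

By a finite Jacobi matrix we mean a real symmetric tridiagonal matrix with nonzero entries next to the diagonal. Let $\cU$ be the closure, in each dimension, of the set of orthogonal matrices whose columns are the eigenvectors of a Jacobi matrix. Up to signs of rows and columns, these eigenvector matrices are exactly the matrices
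\begin{equation}\label{eq:U}
\Big(p_k(x,\nu)\sqrt{\nu(\{x\})}\Big)_{k,x}.
\end{equation}
The class $\cU$ is invariant under reversing the order of the rows. By Lemma \ref{l:tensor} with $\gamma=1$, it is closed under tensor products, with the rows in lexicographic order.

The matrices in the next lemma are weighted Helmert matrices.

\begin{lemma}\label{l:helmert}
Let $c,\sigma>0$, $c^2+\sigma^2=1$, and let $e_0,\dots,e_q$ be the standard basis. Put
\[
h_0=e_0,\qquad h_x=ch_{x-1}+\sigma e_x,\qquad u_x=ce_x-\sigma h_{x-1},\qquad 1\le x\le q,
\]
and $u_0=h_q$. The matrix $U$ with columns $u_0,\dots,u_q$ belongs to $\cU$.
\end{lemma}

\begin{proof}
We use induction on $q$, the case $q=0$ being trivial. By the induction hypothesis, there is a Jacobi matrix $J'$ in the basis $h_1,e_2,\dots,e_q$ of $u_1^\perp$ whose eigenvectors are arbitrarily close to $u_0,u_2,\dots,u_q$. Divide its first row and its first column by $\sigma$, and let the resulting matrix $J''$ act on the span of $e_1,\dots,e_q$, with $J''e_0=0$. The compression of $J''$ to $u_1^\perp$ is $J'$.

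For $\e>0$, $u_1u_1^\top+\e J''$ is a Jacobi matrix. Since $J'$ has simple spectrum, first order perturbation theory shows that its eigenvectors tend to $u_1$ and to the eigenvectors of $J'$ as $\e\to0$.
\end{proof}

\subsection{Large partial sums on a finite set}

\begin{lemma}\label{l:finite}
For each integer $r\ge2$ there are a probability measure $\nu_r$ with $d_r=4(r^4+1)^r$ atoms of equal mass, and real numbers $\alpha_j$, $1\le j<d_r$, such that $\sum\alpha_j^2\le3$ and
\[
\max_{m<n}\Big|\sum_{m\le j<n}\alpha_jp_j(x,\nu_r)\Big|>\frac r3,\qquad x\in\supp\nu_r .
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:helmert} with $q=r^4$ and $c=1-1/r$. Let
\[
v=(\kappa,1,\dots,1),\qquad\kappa=\frac\sigma{1-c},\qquad\kappa^2\le2r .
\]
Then $(v,h_x)=\kappa$ for all $x$, and $\sigma\kappa=1+c$. For $x\ge1$, consider the sum $\sum_kv_kU_{kx}$. The terms with $k<x$ add up to $-(1+c)$, the term $k=x$ equals $c$, and the terms with $k>x$ vanish. The whole sum equals $-1$.

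Form the tensor product of $r$ copies of $U$. In the factors with even numbers, reverse the order of the rows but keep their labels. This is a matrix in $\cU$ of size $d=(q+1)^r$. As coefficients we take the entries of $v^{\otimes r}$, whose squares add up to at most $(q+2r)^r\le2d$.

Fix a column $(x_1,\dots,x_r)$ with all $x_l\ge1$, and sum over the rows which precede the row labeled $(x_1,\dots,x_r)$. Group them by the first position $l$ at which the labels differ. An even position contributes $0$, and an odd one contributes $-c^{l-1}(1+c)(-1)^{r-l}$. So the modulus of this partial sum is
\[
(1+c)\sum_{l\le r,\ l\text{ odd}}c^{l-1}\ge\sum_{l=0}^{r-1}c^l\ge(1-e^{-1})r>0.6\,r .
\]
The proportion of the remaining columns is at most $r/q=r^{-3}$.

Approximate our matrix, up to signs, by a matrix of the form \eqref{eq:U}, and divide the coefficients by $\sqrt d$. We obtain a probability measure $\tilde\nu$ on a set $X$ of $d$ points, a subset $Z\subset X$ with $|Z|\le r^{-3}d$, and numbers $\tilde\alpha_k$ with $\sum\tilde\alpha_k^2\le2$, such that
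\[
\max_n\Big|\sum_{k<n}\tilde\alpha_k\gamma(x)p_k(x,\tilde\nu)\Big|>0.6\,r,\qquad x\in X\setminus Z,
\]
where $\gamma(x)^2=d\cdot\tilde\nu(\{x\})$.

Now use Lemma \ref{l:tensor} with this $\gamma$, with $\nu$ uniform on $X$ and $\nu'$ uniform on $\{\pm1,\pm2\}$. Then $\gamma^2\nu=\tilde\nu$, and on $X'$ we have $|p_1(\xi,\nu')|>0.6$ and $|p_2(\xi,\nu')|=1$. Put $\alpha_{d+k}=\tilde\alpha_k$. The limit functions with indices in $[2d,3d)$ form an orthonormal basis in the space of functions $F(x)p_2(\xi,\nu')$. Let $\alpha_{2d+k}$ be the coefficients of $r1_Z(x)p_2(\xi,\nu')$; their squares add up to at most $1/r$. Let all other $\alpha_j$ vanish.

In the limit $\e\to0$, the maximum in the statement exceeds $0.36\,r$ if $x\notin Z$, and it is at least $r$ if $x\in Z$. So we can take $\nu_r=\nu_\e$ with a small $\e$.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of Theorem \ref{mt}]
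(i) It suffices to consider real coefficients. For $N$ as in \eqref{eq:par}, Theorems \ref{thm:op} and \ref{thm:tr} give $\|\max_{n<N}|S_n|\|\lesssim L\|f\|$, and $L$ is comparable to $\Lambda(N)$. Doubling $K$ multiplies $L$ by a constant. Hence \eqref{eq:max} follows for all $N$ by adding zero coefficients.

(ii) Let $g_j=S_{2^{j+1}}-S_{2^j}$. These functions are orthogonal, and $\sum_j\Lambda(2^{j+1})^2\|g_j\|^2<\infty$. In particular $\sum_j\|g_j\|^2\log^2(j+2)<\infty$, so $S_{2^j}$ converges almost everywhere by the Menshov--Rademacher theorem. By (i),
\[
\sum_j\Big\|\max_{2^j\le n\le2^{j+1}}|S_n-S_{2^j}|\Big\|^2<\infty,
\]
so these maxima tend to zero almost everywhere.

(iii) Let $\mu_1=\nu_2$. For $m\ge2$, let $\mu_m$ be the measure $\nu_{\e_m}$ of Lemma \ref{l:tensor} with $\nu=\mu_{m-1}$, $\gamma=1$, and with $\nu'$ the measure of Lemma \ref{l:finite} for $r=2^m$. Denote the corresponding coefficients by $\alpha_j^{(m)}$. For small $\e_m$, the measure $\mu_m$ has $N_m=d_2d_4\cdots d_{2^m}$ atoms of equal mass. Since $\log N_m\lesssim m2^m$, we have
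\begin{equation}\label{eq:Nm}
\Lambda(N_m)\lesssim2^m .
\end{equation}
By Lemma \ref{l:tensor} with $k=0$, for small $\e_m$ the measure $\mu=\mu_m$ satisfies
\begin{equation}\label{eq:large}
\max_{j_1<j_2}\Big|\sum_{j_1\le j<j_2}\alpha_j^{(m)}p_{jN_{m-1}}(x,\mu)\Big|>\frac{2^m}3,\qquad x\in\supp\mu .
\end{equation}

The polynomials of degree less than $N_m$ depend continuously on the moments. Hence \eqref{eq:large} remains true if each atom of $\mu_m$ is spread over a sufficiently small closed interval around it. Take these intervals disjoint and of total length less than $1/m$. Choose the later $\e$'s so small that all later measures are obtained from $\mu_m$ by such a spreading. Then $\mu_m$ converges weakly to a measure $\mu$ which satisfies \eqref{eq:large} for all $m\ge2$. It has no atoms, and its support is a compact set of Lebesgue measure zero.

Let $w(n)=o(\Lambda(n)^2)$; we may assume $w\ge1$. By \eqref{eq:Nm},
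\[
w_m:=\max_{N_{m-1}\le n<N_m}w(n)=o(4^m).
\]
Choose an infinite set of integers $m\ge2$ along which $\sum2^{-m}\sqrt{w_m}<\infty$. For these $m$ put
\[
c_{jN_{m-1}}=(2^m\sqrt{w_m})^{-1/2}\alpha_j^{(m)},\qquad1\le j<d_{2^m},
\]
and let all other $c_n$ vanish. Then $\sum c_n^2w(n)\le3\sum2^{-m}\sqrt{w_m}<\infty$. By \eqref{eq:large}, at every $x\in\supp\mu$ the oscillation of $S_n(x)$ over $N_{m-1}\le n\le N_m$ exceeds $\frac13(2^m/\sqrt{w_m})^{1/2}$. This tends to infinity, so $\sup_n|S_n(x)|=\infty$.
\end{proof}

\end{document}
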